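\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,stmaryrd}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thm2}{Theorem}
\newtheorem{cor2}[thm2]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\msf}[1]{{\mathsf{#1}}}
\newcommand{\mfr}[1]{{\mathfrak{#1}}}
\newcommand{\ov}[1]{{\overline{#1}}}
\newcommand{\wtd}[1]{{\widetilde{#1}}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\ad}{{\mathrm{ad}}}
\newcommand{\lc}{{\mathrm{lc}}}
\newcommand{\perf}{{\mathrm{perf}}}
\newcommand{\ev}{{\mathrm{ev}}}
\newcommand{\GL}{{\mathrm{GL}}}
\DeclareMathOperator{\Spec}{Spec}
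\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spc}{sp}

\title{Log smooth models of local Shimura varieties at depth zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Takaya found an affinoid with good reduction in every basic unramified local Shimura variety at depth zero. We show that it is the tube over an open subset of a regular log smooth model. Such a model exists around every point of every unramified local Shimura variety, for all $p$ and all depth-zero levels below the hyperspecial one. This gives potentially semistable reduction for these tubes, and for Shimura varieties of abelian type with principal level at an odd unramified prime. We compute the log canonical class of the model and deduce that, for every $p$, semistable reduction can require a wildly ramified extension.
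\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Background}

Let $F/\bb{Q}_p$ be a finite extension with uniformizer $\pi$ and residue field $k=\bb{F}_q$, and put $O=O_{\breve F}$. Let $(G,b,\mu)$ be a local Shimura datum such that $G$ has a reductive model $\cl G$ over $O_F$. At hyperspecial level the local geometry is simple. By Ito \cite{Ito25a}, the tube around a closed point $x$ of the affine Deligne-Lusztig variety $X_\mu(b)$ is the generic fiber of
\[
    R_{\cl G,\mu}=O\llbracket u_1,\dots,u_r\rrbracket .
\]
At the level $\cl G(1)=\Ker(\cl G(O_F)\to\cl G(k))$ one gets a $\cl G(k)$-torsor over this polydisc, in general wildly ramified along the special fiber.

For Lubin-Tate spaces, Yoshida \cite{Yos10} constructed a regular normal crossing model of this torsor and found a Deligne-Lusztig variety in its reduction. Takaya \cite[Theorem 1]{Tak25} extended the second result to all basic unramified data. For a length-zero representative $b$ and $x=[1]$, he found an affinoid $\cl W(0)$ in the torsor that has good reduction over a tame extension of an explicit degree $e$. Its reduction $\msf W(0)$ is a parabolic Deligne-Lusztig variety. He also constructed proper models of the whole torsor as flat closures, and compared them with Yoshida's model in the Lubin-Tate case. Their singularities are not determined in general. Subsequent work has concentrated on positive depth \cite{Tak26} and on $L$-parameters \cite{Fu26}, \cite{CF26}.

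The natural completion of Takaya's theorem would say that the whole torsor, and not just one affinoid, has semistable reduction over a tame extension. We prove that it has log smooth reduction over $\breve F$ itself and semistable reduction over a finite extension. We also prove that this extension cannot always be tame.

\subsection{Log smooth models at depth zero}

Let $\msf P\subset\cl G_k$ be a parabolic subgroup, and let $\msf Q\subset\msf P$ be a smooth connected normal subgroup such that $\msf L=\msf P/\msf Q$ is reductive. We call the inverse image $K\subset\cl G(O_F)$ of $\msf Q(k)$ a \emph{depth-zero level}. These are the levels of \cite[Section 1.2]{Tak25} whose parahoric lies in $\cl G(O_F)$. The case $\msf L=\cl G_k$ gives $\cl G(1)$, and the case $\msf L=1$ gives parahoric levels. The pro-$p$ Iwahori level is another example.

\begin{thm2}\textup{(Theorem \ref{thm:main} and Proposition \ref{prop:W0})}\label{thm2:main}
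Let $p$, $(G,b,\mu)$ and $x$ be arbitrary as above, and let $K$ be a depth-zero level. There is a projective $R_{\cl G,\mu}$-scheme $\cl Y$ whose completion is a formal model of the inverse image of the tube of $x$ in $\cl M_{G,b,\mu,K}$. It carries actions of $\msf L(k)$ and of the stabilizer of $x$ in $G_b(F)$, and it has the following properties.
\begin{enumerate}
    \item $\cl Y$ is regular and log smooth over $O$, and its special fiber has strict normal crossings. The completed local ring at a closed point is $O\llbracket z_0,\dots,z_r\rrbracket/(\wtd t-\pi)$, where
    \begin{equation}\label{eq:shape}
        \wtd t=z_0^{m_0}\cdots z_j^{m_j}\quad(p\nmid m_0)
        \qquad\text{or}\qquad
        \wtd t=(1+z_r)z_0^{m_0}\cdots z_j^{m_j}\quad(j<r).
    \end{equation}
    If $\msf L=1$, then $\cl Y$ is strictly semistable.
    \item There is an integer $N_0$, depending only on $(\cl G_k,\mu,\msf P,\msf Q)$, such that a projective modification of $\cl Y\otimes O[\pi^{1/N_0}]$ with the same generic fiber is strictly semistable.
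    \item If $K=\cl G(1)$, $b$ has length zero and $x=[1]$, then $\cl W(0)$ is the tube over an open subset of the special fiber of $\cl Y$. This subset has multiplicity $e$ and is isomorphic to $\msf W(0)/\mu_e$ up to perfection.
\end{enumerate}
\end{thm2}

The construction is functorial, so it applies to Shimura varieties as well.

\begin{cor2}\textup{(Proposition \ref{prop:global})}
Let $(\mathbf G,\mathbf X)$ be a Shimura datum of abelian type satisfying \textup{(SV5)}, let $p>2$, and let $\mathscr S$ be its integral canonical model over $\breve{\bb Z}_p$ at a neat level that is hyperspecial at $p$. At every depth-zero level, the Shimura variety has a regular log smooth model projective over $\mathscr S$. After a finite extension it has a strictly semistable model projective over $\mathscr S$.
\end{cor2}

This covers, for instance, Siegel modular varieties of every genus with full level $p$. At parahoric level, resolutions were constructed in special cases by Faltings \cite{Fal97} and Genestier \cite{Gen00}, and for many maximal parahorics by Yang-Zachos-Zhao \cite{YZZ26a}, \cite{YZZ26b}. At $\Gamma_1(p)$-type level, Pappas-Rapoport \cite{PR26} study models that are finite over the parahoric ones.

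\subsection{Wild components}

Now let $K=\cl G(1)$. After tilting, a geometric point $y$ of the torsor is a solution $g$ of a Lang equation over a valued field. Let $\lambda(y)$ be the dominant real cocharacter in the Cartan decomposition of $g$, and let $\rho$ be half the sum of the positive roots. By a model over a finite extension $O'$ of $O$, we mean one that is proper over $R_{\cl G,\mu}\otimes O'$ (Definition \ref{defi:model}).

\begin{thm2}\textup{(Theorem \ref{thm:lc})}
The log canonical divisor of $\cl Y$ relative to $R_{\cl G,\mu}$ has valuation
\[
    (q-1)\langle\rho,\lambda(y)\rangle+\tfrac r2
\]
at $y$. It is semiample, so $\cl Y$ has a log canonical model $\cl Y^\lc$. Every component of the special fiber of the normalization of $\cl Y^\lc\otimes O'$ appears in every log smooth model over $O'$.
\end{thm2}

\begin{thm2}\textup{(Theorem \ref{thm:wild})}
Let $F_2/F$ be unramified quadratic, let $G=\Res_{F_2/F}\GL_3$, and let $\mu$ be of Lubin-Tate type at both embeddings. Let $b$ have length zero and let $x=[1]$. If the torsor over the tube of $x$ has a semistable model over the ring of integers of a finite extension $F'/\breve F$, then $q$ divides $[F':\breve F]$.
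\end{thm2}

In particular, the second shape in \eqref{eq:shape} cannot be avoided. The obstruction does not come from the action of wild inertia on $\ell$-adic nearby cycles, which is trivial for log smooth families \cite{Nak98}. We do not determine the smallest possible $N_0$. We also do not treat ramified groups, or parahorics that lie in no hyperspecial subgroup.

\subsection{The method}

The proof has two parts. In characteristic $p$, we compactify the Lang torsor in the direction of $\mu$ by intersecting a log smooth degeneration of the graph of $\mu(t)$ with the graph of Frobenius. Intersecting with Frobenius in this way is Lafforgue's idea for $\GL_n$ \cite{Laf99}. Our degeneration is a space of broken $\bb G_m$-orbits in a wonderful compactification. It is a logarithmic variant of the limits of GIT quotients in \cite{Tha99}, \cite{ORSW23} and \cite{OS25}, and its charts are built from Drinfeld's interpolation \cite{Dri13}.

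The second part transfers the compactification to mixed characteristic, where the Lang equation is available only over perfectoid rings. We define $\cl Y$ as the blowup of an ideal obtained by taking norms. We then identify its completed local rings using Ito's deformation theory. The use of Ito's universal display to write down the Lang equation is taken from \cite{Tak25}. Lemma \ref{lem:Krasner} is a Krasner-type estimate in the tradition of \cite{Fon85} and \cite{Hat12}.

\subsection*{The structure of the paper}
Section \ref{sec:prelim} collects facts on prismatic displays. Section \ref{sec:Lang} compactifies the Lang torsor. Section \ref{sec:model} constructs $\cl Y$, and Section \ref{sec:local} computes its completed local rings. Section \ref{sec:appl} treats the special affinoid and Shimura varieties. Section \ref{sec:wild} computes the log canonical class and exhibits a wild component.

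\subsection*{Notation}
Sans-serif letters denote varieties over $\ov k$, and $\msf G=\cl G_{\ov k}$. The $q$-Frobenius of a variety defined over $k$, and the Frobenius of a prism, are written $\sigma$. We view $\mu$ as a minuscule cocharacter of $\cl G_O$, with the sign convention of \cite{Tak25}. Fix an isomorphism $i\colon\bb G_a^r\cong\cl G^{\mu<0}$ given by root groups, so that $\mu(t)i(u)\mu(t)^{-1}=i(u/t)$.

The letter $C$ denotes a complete algebraically closed extension of $\breve F$, with residue field $\kappa$. The valuations $v$ on $C$ and $C^\flat$ satisfy $v(\pi)=1$ and $v(a)=v(a^\sharp)$. We write $W$ for $W_{O_F}$. A \emph{point} of an $O$-algebra $S$ is an $O$-algebra map $S\to O_C$.

Log schemes and their fiber products are fine and saturated. Unless another boundary is specified, schemes over $O$ or $\ov k[t]$ carry the log structure of the special fiber. For a generically \'etale map of log smooth varieties, $K_{\msf X/\msf Y}$ is the divisor of the determinant of the log differential. We use three standard facts on log smooth varieties over $\ov k$.
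\begin{itemize}
    \item[(L1)] They are normal. The locus where the log structure is trivial, called the \emph{interior}, is dense and determines the log structure \cite{Kat94}.
    \item[(L2)] The normalization in a Galois cover of the interior of degree prime to $p$ is log \'etale \cite[Theorem 7.6]{Ill02}.
    \item[(L3)] There is a log blowup that is smooth with strict normal crossing boundary, and to which actions of smooth groups lift \cite[Section 3.4]{IT14}. It is log \'etale, and it is an isomorphism where the variety and its boundary are already smooth.
\end{itemize}

\section{Preliminaries on prismatic displays}\label{sec:prelim}

\subsection{Degeneration of the group along $\mu$}

In this section, we introduce the variety in which the Frobenius of a display takes its values modulo $\pi$.

Let $\msf G_\mu$ be the toroidal embedding of $\msf G\times\bb G_m=\{(A,t)\}$ whose fan consists of the Weyl conjugates of the ray through $(\mu,1)$ (see \cite[Section 6.2]{BK05}). The description of the big cell shows that $t$ extends to a smooth map to $\bb A^1$, and that
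\[
    \msf m\colon\msf G\times\msf G\times\bb A^1\to\msf G_\mu,\quad (g_2,g_1,t)\mapsto(g_2\mu(t)g_1,t)
\]
is smooth and surjective. For $h\in\cl G^{\mu\geq0}$, the element $h_t=\mu(t)h\mu(t)^{-1}$ is regular at $t=0$, and
\begin{equation}\label{eq:absorb}
    \msf m(g_2,h\,i(tu)g_1,t)=\msf m(g_2h_t\,i(u),g_1,t).
\end{equation}
The group $\msf H=\msf G\times\bb G_m$ acts on $\msf G_\mu$ by $(g,c)\cdot(A,t)=(gA\sigma(g)^{-1},ct)$.

\begin{lem}\label{lem:cell}
Let $\Lambda$ be an $O$-algebra and let $d$ be a non-zero-divisor in its Jacobson radical.
\begin{enumerate}
    \item If $g$ and $\mu(d)g\mu(d)^{-1}$ lie in $\cl G(\Lambda)$, then $g=h\,i(du)$ with $h\in\cl G^{\mu\geq0}(\Lambda)$ and $u\in\Lambda^r$.
    \item If $X=g_2\mu(d)g_1$ with $g_1,g_2\in\cl G(\Lambda)$, then $[X,d]=\msf m(g_2,g_1,d)\in\msf G_\mu(\Lambda/\pi)$ depends only on $(X,d)$.
\end{enumerate}
\end{lem}
\begin{proof}
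The subgroup $\cl G^{\mu\geq0}$ is cut out by the functions of negative weight for conjugation by $\mu$, and their values at $g$ lie in $d\Lambda$. So $g$ lies in the big cell, say $g=h\,i(u')$, and $i(u'/d)$ is integral. This proves (1). Claim (2) follows from (1) and \eqref{eq:absorb}.
\end{proof}

For $g_0\in\cl G(O)$, consider the slice
\[
    \msf S=\bb A^r\times\bb A^1\to\msf G_\mu,\quad(u,t)\mapsto\msf m(1,i(u)g_0,t).
\]

\begin{lem}\label{lem:slice}
The map $\msf G\times\msf S\to\msf G_\mu$ given by $\sigma$-conjugation is smooth.
\end{lem}
\begin{proof}
Since $d\sigma=0$, its differential along $\{1\}\times\msf S$ equals that of $(g,u,t)\mapsto\msf m(g,i(u)g_0,t)$. The latter is surjective by \eqref{eq:absorb} and the smoothness of $\msf m$.
\end{proof}

\subsection{Universal deformations}

A prism is a bounded $O_F$-prism over $O$, and a \emph{display} is a prismatic $(\cl G,\mu)$-display \cite[Section 2.2]{Tak25}. A \emph{frame} of a display over $(\Lambda,I)$ consists of a generator $d$ of $I$ and a trivialization in which the Frobenius is $X\sigma$ with $X\in\cl G(\Lambda)\mu(d)\cl G(\Lambda)$. Frames exist \'etale locally. A change of frame replaces $(X,d)$ by $(\iota X\sigma(\iota)^{-1},cd)$, so it moves $[X,d]$ by the image of $(\iota,c)$ in $\msf H(\Lambda/\pi)$. Put
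\[
    \bX(u,t)=\bigl(\mu(t-\pi)i(u)g_0,\ t-\pi\bigr).
\]
Every display over $(O,(\pi))$ has a frame $\bX(0)$ for some $g_0\in\cl G(O)$. On power series rings over $O$, the Frobenius raises the variables to the $q$-th power.

\begin{thm}\textup{(Ito)}\label{thm:Ito}
Let $\mfr S$ be a power series ring over $O$, let $d\in\mfr S$ have constant term $-\pi$, and let $B=\mfr S/d$.
\begin{enumerate}
    \item Displays over $B$ are equivalent to displays over $(\mfr S,(d))$. The coproduct of $(\mfr S,(d))$ with any prism over $B$ exists and is a flat cover of that prism.
    \item The display over $R_{\cl G,\mu}=O\llbracket u,t\rrbracket/(t-\pi)$ with frame $\bX(u,t)$ is a universal deformation of $\bX(0)$. That is, every deformation over such a ring $B$ is its pullback along a unique local map $R_{\cl G,\mu}\to B$.
    \item The completion of the integral local Shimura variety at $x\in X_\mu(b)(\ov k)$, together with its shtuka, is represented by such a universal deformation.
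\end{enumerate}
\end{thm}

For (1), see \cite[Section 6]{Ito25b}. For (2) and (3), see \cite[Theorems 4.4.2 and 5.3.5]{Ito25a} and \cite[Sections 2.1 and 2.2]{Tak25}. We need the following normal form for first-order deformations.

\begin{lem}\label{lem:first}
Let $\mfr S$ be a power series ring over $O$, possibly in no variables. Let $\Phi=(\wtd u,\wtd t)\in\mfr S^{r+1}$ have constant term zero, and put $d=\wtd t-\pi$. Let $\mfr S[M]$ be the trivial square-zero extension by a finite free module $M$, with $\sigma(M)=0$, and let $I$ be a principal ideal lifting $(d)$. Consider a display over $(\mfr S[M],I)$ and a frame $\bX(\Phi)$ of its reduction to $\mfr S$.

Then the $\tau\in M^{r+1}$ for which this frame lifts to a frame $\bX(\Phi+\tau)$ form one coset of $dM^{r+1}$, and $\tau$ determines the lift.
\end{lem}
\begin{proof}
As $\mfr S[M]$ is strictly henselian, the frame has a lift $(g_2\mu(d')g_1,d')$. By Lemma \ref{lem:cell} (1) applied modulo $M$, we can write $g_1=h\,i(d'a)i(u')g_0$ with $u'\equiv\wtd u$ modulo $M$. So the Frobenius matrix is $\iota\mu(d')i(u')g_0$ with $\iota\equiv1$ modulo $M$. Such elements $\iota$ satisfy $\sigma(\iota)=1$, so they act on frames by left multiplication. This proves existence. Write $\tau'-\tau=(a,a')\in M^r\times M$. The only possible change of frame from $\bX(\Phi+\tau)$ to $\bX(\Phi+\tau')$ is $c=1+a'/d$ and $\iota=\mu(c)i(a/d)$. It is integral if and only if $d$ divides $\tau'-\tau$.
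\end{proof}

\subsection{Depth-zero level structures}

\begin{defi}
A \emph{versal pair} $(R,\cl P)$ consists of an adic $O$-algebra $R$ that is formally smooth and formally of finite type, and a display $\cl P$ over the $\pi$-adic ring $R$ whose completion at each maximal ideal is a universal deformation.
\end{defi}

A map of versal pairs induces isomorphisms on completed local rings. It is therefore regular, as the rings are excellent. Fix a depth-zero level $K$. The level structures on the shtuka of $\cl P$ form a finite \'etale scheme $Y$ over $R[1/\pi]$ (see \cite[Section 1.2]{Tak25} and \cite[Lemma 15.6]{Sch17}). Let $S$ be the normalization of $R$ in $Y$. In characteristic $p$, put
\[
    \msf Z^\circ=\{(A,t,x)\in\msf G\times\bb G_m\times\msf G/\msf Q\mid A\sigma(x)=x\}\cong\bb G_m\times\msf G/\msf Q(k).
\]
It is finite \'etale over $\msf G\times\bb G_m$, and $\msf H\times\msf L(k)$ acts on it. Dividing the description in \cite[Lemma 1.9]{Tak25} by $\msf Q(k)$ gives the following.

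\begin{lem}\label{lem:tilt}
Let $R'$ be a $\pi$-torsion free perfectoid $R$-algebra with a frame $(X,d)$ over $W(R'^\flat)$. The tilt of $Y\otimes_RR'$ is the pullback of $\msf Z^\circ$ along $[X,d]$, compatibly with base change and change of frame.
\end{lem}

\begin{defi}\label{defi:model}
Let $O'$ be the ring of integers of a finite extension $F'/\breve F$. A \emph{model over $O'$} is a $\pi$-torsion free proper $R\otimes O'$-scheme with generic fiber $Y\otimes F'$. It is \emph{log smooth} (resp.\ \emph{semistable}) if its completed local rings at closed points are those of log smooth (resp.\ semistable) $O'$-schemes.
\end{defi}

\section{Compactification of the Lang torsor}\label{sec:Lang}

\subsection{Linear charts}

In this section, we work over $\ov k$. Let $\ov{\msf L}^\ad$ be the wonderful compactification of $\msf L^\ad$, and put
\[
    \msf V=\msf G\times^{\msf P}\ov{\msf L}^\ad\supset\msf V^\circ=\msf G\times^{\msf P}\msf L^\ad .
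\]
This is a smooth projective variety defined over $k$, with interior $\msf V^\circ$ and an action of $\msf G\times\msf L^\ad$. Let $\bb G_m$ act through $\mu$.

When $\msf L=\msf G$, let $\Theta$ be the polar divisor of an invariant volume form on $\msf G^\ad$, viewed as a log form on $\msf V$. It is the boundary divisor attached to $2\rho$, so it is ample \cite[Section 6.1]{BK05}, and $\sigma^*\Theta=q\Theta$.

\begin{lem}\label{lem:chart}
The log tangent bundle of $\msf V$ is generated by $\Lie(\msf G\times\msf L^\ad)$. Moreover, $\msf V$ is covered by $\bb G_m$-stable affine spaces $\Omega$ with coordinates of weights $0,\pm1$, in which the boundary is a union of coordinate hyperplanes. If $\msf L=\msf G$, exactly $r$ of the non-boundary coordinates of $\Omega$ have nonzero weight.
\end{lem}
\begin{proof}
After conjugation, a maximal torus $\msf T\subset\msf P$ contains the image of $\mu$. Let $\msf T'$ be its image in $\msf L^\ad$. The big cell of $\msf V$ is $\msf U\times\bb A^l\times\msf U'$. Here $\msf U$ is a product of root groups of $\msf G$, which is maximal unipotent if $\msf L=\msf G$. The group $\msf U'$ is maximal unipotent in $\msf L^\ad$, and $\bb A^l\supset\msf T'$ has the simple roots as coordinates, up to sign. The actions of $\msf U$ and $\msf T'\msf U'$ generate the log tangent bundle there. The torus $\msf T$ acts by roots on the coordinates of $\msf U\times\bb A^l$, and trivially on $\msf U'$. The translates of the big cell under the two Weyl groups contain all $\msf T\times\msf T'$-fixed points, so they cover $\msf V$. The claims follow since $\mu$ is minuscule.
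\end{proof}

\subsection{Broken orbits}

In this section, we degenerate the graph of $\mu(t)\colon\msf V\to\msf V$.

\begin{const}\label{const:GIT}
Let $\bb G_m$ act on $\msf V\times\bb A^2$ by $s(x,a,b)=(\mu(s)x,sa,s^{-1}b)$. Embed $\msf V$ by a very ample $\msf G\times\msf L^\ad$-linearized line bundle $\cl L$, using homogeneous coordinates that are weight vectors. For $c\in\frac12\bb Z$, twist the linearization by $c$. The invariant sections are then spanned by the products
\begin{equation}\label{eq:invariants}
    fa^\alpha b^\beta,\qquad f\in\Gamma(\cl L^N)\text{ of weight }w,\quad w+\alpha-\beta=Nc .
\end{equation}
A point $(x,a,b)$ lies in the semistable locus $\msf U_c$ if and only if both of the following hold:
\begin{itemize}
    \item $a\neq0$, or $x$ has a nonzero coordinate of weight $\geq c$;
    \item $b\neq0$, or $x$ has a nonzero coordinate of weight $\leq c$.
\end{itemize}
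The quotient $\msf V_c=\msf U_c/\!/\bb G_m$ is projective over $\bb A^1$ via $t=ab$. Over $t\neq0$ we identify it with $\bb G_m\times\msf V$ by setting $a=1$. If $c\notin\bb Z$, then $\msf U_c$ has no fixed points. By Lemma \ref{lem:chart} the action on it is then free, so $\msf U_c\to\msf V_c$ is a $\bb G_m$-torsor.

Choose $c_j=c_0-j\in\frac12+\bb Z$ for $0\leq j\leq n$, with $c_0$ above and $c_n$ below all weights of the coordinates. Let $\wtd{\msf V}$ be the normalization of the closure of $\bb G_m\times\msf V$ in the product of the $\msf V_{c_j}$ over $\bb A^1$. We have $\msf U_{c_0}=\{a\neq0\}$ and $\msf U_{c_n}=\{b\neq0\}$. So the maps $(t,x)\mapsto x$ and $(t,x)\mapsto\mu(t)x$ extend to $\ev_0,\ev_1\colon\wtd{\msf V}\to\msf V$.
\end{const}

\begin{prop}\label{prop:broken}
The variety $\wtd{\msf V}$ is log smooth over $\ov k$, with interior $\bb G_m\times\msf V^\circ$. If $\msf L=1$, it is smooth and $\dv(t)$ is reduced with strict normal crossings. If $\msf L=\msf G$, then the map $(t,\ev_0)$ satisfies
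\[
    2K_{\wtd{\msf V}/\bb A^1\times\msf V}=\ev_0^*\Theta-\ev_1^*\Theta+r\dv(t).
\]
\end{prop}
\begin{proof}
\emph{Step 1: a torsor over $\wtd{\msf V}$.} Let $\msf C\to\wtd{\msf V}$ be the $\bb G_m^{n-1}$-torsor of lifts $y_j=(x_j,a_j,b_j)\in\msf U_{c_j}$ with $a_0=b_n=1$. Over $t\neq0$ we have $y_j=\ell_jy_{j-1}$ for units $\ell_j$, and
\[
    a_j=\ell_1\cdots\ell_j,\quad b_j=\ell_{j+1}\cdots\ell_n,\quad t=\ell_1\cdots\ell_n .
\]
We claim that $\ell_j$ is regular on $\msf C$. Let $c=c_j+\frac12$. Both $y_{j-1}$ and $y_j$ lie in $\msf U_c$, and by density they have the same image in $\msf V_c$. So, near a given point of $\msf C$, both lie in the affine open set where one section \eqref{eq:invariants} is nonzero. Since $y_{j-1}\in\msf U_{c+1/2}$, this set has a function $h$ of weight $w>0$ with $h(y_{j-1})\neq0$. Indeed, take $a$, or the $N$-th power of a coordinate of weight $>c$ divided by that section. Then $\ell_j^w=h(y_j)/h(y_{j-1})$, and the claim follows by normality.

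As $\msf C$ is finite over $\prod_j\msf U_{c_j}$, it is now an open subset of the normalized closure of
\begin{equation}\label{eq:chain}
    \{\ell_j\neq0,\ x_j=\mu(\ell_j)x_{j-1}\ (1\leq j\leq n)\}\subset\bb A^n\times\msf V^{n+1}.
\end{equation}

At a closed point of $\msf C$, the points $x_{j-1}$ and $x_j$ lie in a common chart $\Omega_j$ of Lemma \ref{lem:chart}. This is clear if $\ell_j\neq0$. If $\ell_j=0$, both lie in the affine set $\{f\neq0\}\subset\msf V$ found above. On this set, functions of positive weight vanish at $x_j$, functions of negative weight vanish at $x_{j-1}$, and invariant functions agree at the two points. Hence $\lim_{s\to0}\mu(s)x_{j-1}=\lim_{s\to\infty}\mu(s)x_j$, and any chart containing this limit will do.

\emph{Step 2: transversality.} Write $\Omega_j=\Omega^+\times\Omega^0\times\Omega^-$ according to weights. The closure $\Gamma_j$ of the graph $\{x'=\mu(\ell)x\}$ in $\bb A^1\times\Omega_j\times\Omega_j$ is isomorphic to $\bb A^1\times\Omega_j$, via
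\begin{equation}\label{eq:interp}
    x=(y^+,y^0,\ell y^-),\qquad x'=(\ell y^+,y^0,y^-).
\end{equation}
Give it the log structure defined by $\ell$ and the boundary coordinates. It is log smooth over $\bb A^1$. Form the log fiber product $\Gamma=\Gamma_1\times_{\msf V}\cdots\times_{\msf V}\Gamma_n$. Let $T\Gamma_j$ be the log tangent bundle relative to $\bb A^1$. By the infinitesimal lifting criterion, $\Gamma$ is log smooth over $\bb A^n$ if
\begin{equation}\label{eq:transversal}
    \bigoplus_{j=1}^nT\Gamma_j\to\bigoplus_{j=1}^{n-1}x_j^*T\msf V,\quad(\xi_j)\mapsto\bigl(dx'(\xi_j)-dx(\xi_{j+1})\bigr)_j
\end{equation}
is surjective.

Let $\xi\in\Lie(\msf G\times\msf L^\ad)$ have weight $w$. If $w\geq0$, then $(\xi,\ell^w\xi)$ is a log vector field on each $\Gamma_i$, as one checks over $\ell\neq0$. Fix $j$. Take $\xi_i=0$ for $i\leq j$, and $\xi_i=(\ell_{j+1}\cdots\ell_{i-1})^w(\xi,\ell_i^w\xi)$ for $i>j$. The image of this element is $-\xi$ in the $j$-th place and zero elsewhere. If $w<0$, use $(\ell^{-w}\xi,\xi)$ on the $\Gamma_i$ with $i\leq j$ in the same way. By Lemma \ref{lem:chart}, the map \eqref{eq:transversal} is surjective.

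By (L1), $\Gamma$ is normal with dense interior. It is finite over the ordinary fiber product. So it is the part of the normalized closure of \eqref{eq:chain} that lies over the chosen charts. Hence $\msf C$ and $\wtd{\msf V}$ are log smooth. If $\msf L=1$, then $\Gamma$ is smooth over $\bb A^n$, and the second claim follows from $t=\ell_1\cdots\ell_n$.

\emph{Step 3: the log Jacobian.} Let $\msf L=\msf G$. The action of $\bb G_m^{n-1}$ trivializes the relative log tangent bundles of both $\msf C\to\wtd{\msf V}$ and $\bb A^n\to\bb A^1$. So the pullback of $K_{\wtd{\msf V}/\bb A^1\times\msf V}$ is $K_{\Gamma/\bb A^n\times\msf V}$. Adding the component $dx(\xi_1)$ to \eqref{eq:transversal} gives a block triangular square matrix. Hence
\[
    K_{\Gamma/\bb A^n\times\msf V}=\sum_jK_{\Gamma_j/\bb A^1\times\msf V}.
\]
Let $n_\pm$ be the number of non-boundary coordinates of $\Omega_j$ of weight $\pm1$, so that $n_++n_-=r$. By \eqref{eq:interp}, the $j$-th term is $n_-\dv(\ell_j)$. The standard log volume form of $\Omega_j$ has weight $n_+-n_-$. So does the equation of $\Theta$ on $\Omega_j$, because the quotient of the two is invariant. Thus
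\[
    x_{j-1}^*\Theta-x_j^*\Theta+r\dv(\ell_j)=2n_-\dv(\ell_j).
\]
Summing over $j$ gives the formula.
\end{proof}

\begin{const}\label{const:X}
Take $N$ so divisible that the invariant sections of degree $N$ embed each $\msf V_{c_j}$ over $\bb A^1$, and put $M=\Gamma(\cl L^N)^\vee$. These sections are generated over $\ov k[t]$ by $fa^{Nc_j-w}$ for $w\leq Nc_j$ and $fb^{w-Nc_j}$ for $w>Nc_j$. At $(x,1,t)$ they are the coordinates of $x$ in the lattice $M[t]+t^{Nc_j}\mu(t)^{-1}M[t]$. On $\msf G_\mu$, consider
\[
    \cl M_j=(M\otimes\cl O)+t^{Nc_j}A^{-1}(M\otimes\cl O)\subset M\otimes\cl O[1/t].
\]
Its pullback along $\msf m$ is the translate of that lattice by $g_1^{-1}$, so it is a vector bundle. Let $\msf X$ be the normalized closure of $\msf G\times\bb G_m\times\msf V$ in the product over $\msf G_\mu$ of the bundles of lines in the $\cl M_j$.

Then $\msf X$ is projective over $\msf G_\mu$, and its pullback along $\msf m$ is $\msf G\times\msf G\times\wtd{\msf V}$, via $x\mapsto g_1x$. In particular $\msf X$ is log smooth, and the maps $x$ and $Ax$ extend to $\ev_0,\ev_1\colon\msf X\to\msf V$. The action
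\[
    (h_2,h_1,l,c)\cdot(A,t,x)=(h_2Ah_1^{-1},ct,h_1xl^{-1})
\]
of $\msf G\times\msf G\times\msf L^\ad\times\bb G_m$ respects the $\cl M_j$, so it extends to $\msf X$.
\end{const}

\subsection{Intersection with the graph of Frobenius}

\begin{thm}\label{thm:Z}
There is a smooth variety $\msf Z$, projective over $\msf G_\mu$, with $\msf Z[1/t]=\msf Z^\circ$ and the following properties.
\begin{enumerate}
    \item The action of $\msf H\times\msf L(k)$ extends to $\msf Z$.
    \item The divisor $\dv(t)$ has strict normal crossings, and $\msf Z$ is log smooth over $\bb A^1$. If $\msf L=1$, then $\dv(t)$ is reduced.
    \item If $\msf L=\msf G$, then $x$ extends to a map $\msf Z\to\msf V$, and $2K_{\msf Z/\msf G_\mu}=(q-1)x^*\Theta+r\dv(t)$.
\end{enumerate}
\end{thm}
\begin{proof}
The map $(t,\ev_0)\colon\msf X\to\bb A^1\times\msf V$ is equivariant, and the group generates the log tangent bundle of the target. So it is surjective on log tangent bundles, hence log smooth. Let $\msf Z_1$ be the equalizer of $\ev_0$ and $\sigma\circ\ev_1$ in log schemes. It is finite over $\msf X$.

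We check that $\msf Z_1$ is log smooth over $\bb A^1$. Let $T_0\subset T$ be a strict square-zero thickening of affine log schemes over $\bb A^1$, and let $T_0\to\msf Z_1$ be given. Choose a lift $\xi\colon T\to\msf X$. Since $\sigma$ kills log differentials, $\sigma\circ\ev_1\circ\xi$ does not depend on $\xi$. Since $(t,\ev_0)$ is log smooth, we may choose $\xi$ so that $\ev_0\circ\xi$ equals this map. This gives the required lift to $\msf Z_1$.

The interior of $\msf Z_1$ is $\{(A,t,x)\mid x\in\msf V^\circ,\ A\sigma(x)=x\}$, where $x=\ev_1$. It is finite \'etale over $\msf G\times\bb G_m$, because the Lang cover makes it constant with fiber $\msf V^\circ(k)$. It is dense, so it equals $\msf Z_1[1/t]$. The variety $\msf Z^\circ$ is a Galois cover of one of its components, with group $Z_{\msf L}(k)$ of order prime to $p$. Let $\msf Z_2$ be the normalization of $\msf Z_1$ in $\msf Z^\circ$, and let $\msf Z$ be its resolution (L3). If $\msf L=1$, we take $\msf Z=\msf Z_1$, whose log structure is pulled back from $\msf X$. Now (1) and (2) follow from (L2), (L3) and Proposition \ref{prop:broken}.

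For (3), $\ev_0$ has zero log differential on $\msf Z_1$. So the surjection from the log differentials of $\msf X/\bb A^1$ to those of $\msf Z_1/\bb A^1$ factors through those of $\msf X/\bb A^1\times\msf V$. The resulting map is an isomorphism, as the ranks agree. Hence $K_{\msf Z_1/\msf G_\mu}$ is the pullback of $K_{\msf X/\msf G_\mu\times\msf V}$. Now apply Proposition \ref{prop:broken} and $\sigma^*\Theta=q\Theta$, and note that $\msf Z\to\msf Z_1$ is log \'etale.
\end{proof}

Put $\msf Z_{\msf S}=\msf Z\times_{\msf G_\mu}\msf S$, and let $\msf F$ be its fiber over the origin of $\msf S$. By Lemma \ref{lem:slice}, the map $\msf G\times\msf Z_{\msf S}\to\msf Z$ is smooth. So $\msf Z_{\msf S}$ is smooth of dimension $r+1$ and also satisfies (2).

\section{Construction of integral models}\label{sec:model}

\subsection{Ideals attached to boundary divisors}

In this section, we transfer divisors from $\msf Z$ to a versal pair $(R,\cl P)$.

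\begin{defi}
A \emph{$\msf Z$-structure} on a display over $(\Lambda,I)$ with frame $(X,d)$ is a lift of $[X,d]$ to a map $\Spf(\Lambda/\pi)\to\msf Z$, where $\Lambda/\pi$ has the $I$-adic topology. Changes of frame transport $\msf Z$-structures through the action of $\msf H$. They satisfy flat descent, so the notion makes sense without a frame.
\end{defi}

By Lemma \ref{lem:tilt} and the properness of $\msf Z\to\msf G_\mu$, a point $y$ of $S$ is the same as a point of $R$ together with a $\msf Z$-structure $\zeta_y$ over $W(O_{C^\flat})$. Let $\Delta$ be a divisor on $\msf Z$ supported on $t=0$. It is $\msf H$-invariant, as $\msf H$ is connected. So the valuation $\delta_\Delta(y)$ of a local equation of $\Delta$ at $\zeta_y$ does not depend on the frame. We have $\delta_{\dv(t)}=1$, so $\delta_\Delta$ is bounded.

\begin{prop}\label{prop:ideal}
Suppose that $\Delta\geq0$ and that $\cl O(-\Delta)$ is globally generated relative to $\msf G_\mu$. Then there are $N\geq1$ and an ideal $J\subset S$, containing a power of $\pi$, such that $v(y(J))=N\delta_\Delta(y)$ for every point $y$. The normalized blowup of $J$ depends only on $\Delta$, and it commutes with maps of versal pairs.
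\end{prop}
\begin{proof}
The Rees valuations of such an ideal come from points, so its integral closure is determined by $N\Delta$. Integral closure and normalization commute with regular base change. This proves the last sentence, and it allows us to construct $J$ \'etale locally on $\Spf R$.

We may therefore assume that $R/\pi$ has a $p$-basis $u_1,\dots,u_r\in R$. Let $R_n=R[\pi^{1/p^n},u^{1/p^n}]$. The $\pi$-adic completion $R_\infty$ of $\varinjlim R_n$ is perfectoid. As $R/\pi\to R_\infty/\pi$ is a universal homeomorphism, we may also assume that there is a frame over $W(R_\infty^\flat)$. Choose generators $f_0,\dots,f_m$ of $\cl O(-\Delta)$ on $\msf Z\times_{\msf G_\mu}\Spec R_\infty^\flat$. By Lemma \ref{lem:tilt}, they give elements $f_i^\sharp\in S\otimes_RR_\infty[1/\pi]$.

Let $y'$ and $y''$ be extensions of $y$ to $S\otimes_RR_\infty$. They induce the same map $R_\infty\to\kappa$. So the two frames over $W(O_{C^\flat})$ differ by an element that becomes trivial in $\msf H(\kappa)$. This element identifies the two pullbacks of $\cl O(-\Delta)$, compatibly with their inclusions in $O_{C^\flat}$, and over $\kappa$ this identification is the identity. Hence $v(f_i(y')-f_i(y''))>\delta_\Delta(y)$, and the same holds for $f_i^\sharp$.

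Choose $h_i\in S\otimes_RR_n[1/\pi]$ with $v(h_i-f_i^\sharp)>\sup\delta_\Delta$ at all points. Let $\wtd f_i\in S[1/\pi]$ be the norm of $h_i$, and let $N$ be the rank of $R_n$ over $R$, which is a power of $p$. Then $\wtd f_i(y)$ is a product of $N$ values of $h_i$ at extensions of $y$, so
\begin{equation}\label{eq:norm}
    v\bigl(\wtd f_i(y)-f_i^\sharp(y')^N\bigr)>N\delta_\Delta(y).
\end{equation}
In particular $\min_iv(\wtd f_i(y))=N\delta_\Delta(y)\geq0$, so $\wtd f_i\in S$ by normality. The $\wtd f_i$ have no common zero on $Y$. Thus $J=(\wtd f_0,\dots,\wtd f_m)$ has the required properties.
\end{proof}

\begin{const}\label{const:Y}
The Picard group of $\msf Z^\circ$ is torsion, since $\msf Z^\circ$ has a finite cover by $\bb G_m\times\msf G$. So there is an $\msf L(k)$-invariant divisor $\Delta\geq0$, supported on $t=0$, such that $\cl O(-\Delta)$ is very ample relative to $\msf G_\mu$. Fix one, and let $\cl Y\to\Spec S$ be the normalized blowup of Proposition \ref{prop:ideal}. It is a projective model over $O$. It carries an action of $\msf L(k)$ and is functorial in $(R,\cl P)$.
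\end{const}

\subsection{The specialization map}

In this section, $R=R_{\cl G,\mu}$. Let $\cl Y_x$ be the fiber of $\cl Y$ over the closed point. Let $y$ be a point of $S$ that is local on $R$. It has a specialization $\spc(y)\in\cl Y_x(\kappa)$. The display over $W(\kappa)$ has the frame $\bX(0)$, in which $\zeta_y$ specializes to a point $\ov\zeta_y\in\msf F(\kappa)$.

\begin{prop}\label{prop:sp}
There is an isomorphism $\cl Y_x^\perf\cong\msf F^\perf$ that sends $\spc(y)$ to $\ov\zeta_y$ for all such $y$.
\end{prop}
\begin{proof}
In the proof of Proposition \ref{prop:ideal}, use the frame $\bX([u^\flat],[\pi^\flat])$, and choose the $f_i$ so that they define a closed immersion. The $\wtd f_i$ define a finite map $\cl Y_x\to\bb P^m$. The $f_i^N$ define a map $\msf F\to\bb P^m$ that is a universal homeomorphism onto its image. By \eqref{eq:norm}, the points $\spc(y)$ and $\ov\zeta_y$ have the same image. Every point of $\cl Y_x$ is a specialization, since $\cl Y$ is $\pi$-torsion free. So we get a map $\cl Y_x^\perf\to\msf F^\perf$ that is the perfection of a finite map. It remains to show that each $\msf z\in\msf F(\ov k)$ has exactly one preimage.

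Let $B'$ be the completed local ring of $\msf Z_{\msf S}$ at $\msf z$. By Lemma \ref{lem:tilt}, the set of Berkovich points $y$ with $\ov\zeta_y=\msf z$ is a continuous image of the generic fiber of $\Spf B'$ over $\ov k\llbracket t\rrbracket$. That space is nonempty, and it is connected because $B'$ is normal and local \cite[Theorem 7.4.1]{dJ95}. The same set is the disjoint union of the tubes of the preimages of $\msf z$, which are open and nonempty. So there is exactly one preimage.
\end{proof}

\section{Completed local rings}\label{sec:local}

In this section, we prove parts (1) and (2) of Theorem \ref{thm2:main}. Until Theorem \ref{thm:main}, we take $R=R_{\cl G,\mu}$ and fix $\msf z\in\msf F(\ov k)$.

\subsection{Lifting the local ring}\label{ssec:lift}

Let $B'=\ov k\llbracket z_0,\dots,z_r\rrbracket$ be the completed local ring of $\msf Z_{\msf S}$ at $\msf z$. Let $\ov\Phi=(\ov u,\ov t)\in B'^{r+1}$ be the coordinates of the map to $\msf S$. By Theorem \ref{thm:Z}, $\ov t$ is a unit times a monomial, and the log form $d\log\ov t$ is nonzero at $\msf z$. If some exponent is prime to $p$, we absorb the unit into that variable. Otherwise the unit, normalized to have value $1$ at $\msf z$, can be taken as $1+z_r$. So we may assume that $\ov t$ is the reduction of an element $\wtd t\in\mfr S=O\llbracket z_0,\dots,z_r\rrbracket$ of the form \eqref{eq:shape}.

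Choose a lift $\Phi=(\wtd u,\wtd t)$ of $\ov\Phi$ with constant term zero such that the Jacobian matrices at the origin satisfy the following condition:
\begin{equation}\label{eq:kernel}
    \Ker\Jac(\Phi)(0)\to\Ker\Jac(\ov\Phi)(0)\text{ is surjective.}
\end{equation}
This is possible. The linear part of $\wtd t$ is $0$ or $z_0$, so $\Ker\Jac(\ov\Phi)(0)$ lifts to a direct summand of $O^{r+1}$ on which it vanishes. We lift the linear part of $\ov u$ so that it vanishes there too.

Put $d=\wtd t-\pi$ and $B=\mfr S/d$. This is a $\pi$-torsion free regular local ring of dimension $r+1$. The frame $\bX(\Phi)$ defines a deformation of $\bX(0)$. By Theorem \ref{thm:Ito}, it is the pullback of $\cl P$ along a local map
\[
    f\colon R\to B .
\]
The map $\Spec B'\to\msf Z$ is a $\msf Z$-structure on it over $(\mfr S,(d))$, which we call \emph{tautological}.

\subsection{Descent of the level structure}

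Let $B_n=O\llbracket z^{1/q^n}\rrbracket/d$, and let $B_\infty$ be the $\pi$-adic completion of $\varinjlim B_n$. It is the perfectoid ring attached to the perfection of $(\mfr S,(d))$. By Lemma \ref{lem:tilt}, the tautological $\msf Z$-structure gives a map $\Spec B_\infty[1/\pi]\to Y$ over $f$.

\begin{lem}\label{lem:Krasner}
Let $\beta\colon B\to O_C$ be a local map with $\beta(z_i)\neq0$ for all $i$. All extensions of $\beta$ to $B_\infty$ give the same point of $Y(C)$.
\end{lem}
\begin{proof}
An extension is a choice of elements $z_i^\flat$ with $(z_i^\flat)^\sharp=\beta(z_i)$. A second choice has the form $z_i'^\flat=\epsilon^{a_i}z_i^\flat$, where $a_i\in\bb Z_p$ and $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$. Note that $v(\epsilon-1)=v(p)p/(p-1)\geq q/(q-1)$. Let $\varpi$ be a $z_i^\flat$ of smallest valuation. Then $0<v(\varpi)\leq v(\ov t(z^\flat))=1$. Put $c=\frac1{q-1}+v(\varpi)$.

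We first bound the change of frame $\iota\in\cl G(W(O_{C^\flat}))$ between the two choices. Let $\eta=[\varpi]([\epsilon^{1/q}]-1)$. It divides $\sigma(\eta)$, and it is nonzero both modulo $\pi$ and in $O_C$. Hence $W(O_{C^\flat})/\eta$ has no $\pi$-torsion and no $d$-torsion, and it is a bounded prism. The two maps from $\mfr S$ to this prism agree. So $\iota\equiv1$ modulo $\eta$, and its reduction $\ov\iota$ modulo $\pi$ is trivial modulo elements of valuation $\geq c$.

Next we join the two choices by a disc. Let $\Lambda=O_{C^\flat}\langle w_0,\dots,w_r\rangle$, and map $B'\to\Lambda$ by $z_i\mapsto z_i^\flat(1+(\epsilon-1)w_i)$. The two choices are the values at $w=0$ and at some $w=w'$. Let $(A,t,x)\in\msf Z^\circ(\Lambda[1/t])$ be the tautological point, so that $A=\mu(t)i(u)g_0$. Let $A_0,t_0,u_0,x_0$ be the values at $w=0$. Since $\ov t$ is a unit times a monomial, $t/t_0\in1+(\epsilon-1)\Lambda$. Also $u-u_0\in\varpi(\epsilon-1)\Lambda^r$. Let $\msf G(\Lambda)_a$ be the subgroup of elements that are trivial modulo elements of valuation $\geq a$. Then
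\[
    AA_0^{-1}=\mu(t/t_0)\,i\bigl((u-u_0)/t_0\bigr)\in\msf G(\Lambda)_c .
\]
As $\mu$ is minuscule, the map $h\mapsto A_0\sigma(h)A_0^{-1}$ sends $\msf G(\Lambda)_a$ into $\msf G(\Lambda)_{qa-1}$ for $a\geq c$. We have $qa-1\geq a+(q-1)v(\varpi)$ for such $a$. So $h\mapsto A\sigma(h)A_0^{-1}$ is a contraction of $\msf G(\Lambda)_c$, and there is a unique $h\in\msf G(\Lambda)_c$ with $A=hA_0\sigma(h)^{-1}$.

The same uniqueness holds over $O_{C^\flat}$, so $h(0)=1$ and $h(w')=\ov\iota$. Now $x$ and $hx_0$ are sections of a finite \'etale cover of the connected scheme $\Spec\Lambda[1/t]$, and they agree at $w=0$. Hence $x(w')=\ov\iota x_0$, which is the claim.
\end{proof}

\begin{prop}\label{prop:crystal}
The map $\Spec B_\infty[1/\pi]\to Y$ factors through $\Spec B[1/\pi]$. The tautological $\msf Z$-structure extends uniquely to a compatible system of $\msf Z$-structures on all prisms over $B$.
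\end{prop}
\begin{proof}
By \cite[Proposition 5.4.53]{GR03}, the map is defined over some $B_n[1/\pi]$. The map $\Spec B_n[1/\pi]\to Y\otimes_RB$ is finite flat, so its image is open and closed. By Lemma \ref{lem:Krasner}, the image has a single geometric point over $\beta$. So it has degree one over the connected scheme $\Spec B[1/\pi]$. This proves the first claim.

Let $\mfr S^{(1)}$ be the self-coproduct of $(\mfr S,(d))$ over $B$. By Theorem \ref{thm:Ito} (1) and flat descent, it suffices to show that the two pullbacks of the tautological $\msf Z$-structure to $\mfr S^{(1)}$ agree. The ring $\Lambda=\mfr S^{(1)}/\pi$ is flat over $B'$ and $\ov t$-adically complete, so we may compare them over $\Lambda[1/\ov t]$. There they are sections of a finite \'etale cover, and the locus where they differ is open and closed. If it is nonempty, they differ along some map $\Lambda\to O_{C^\flat}$ that sends $\ov t$ to a pseudo-uniformizer. This map lifts to a map of prisms $\mfr S^{(1)}\to W(O_{C^\flat})$. We obtain two points of $B_\infty$ that agree on $B$ and have different images in $Y$. This contradicts the first claim.
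\end{proof}

\subsection{Rigidity}

We give $O[\varepsilon]$, where $\varepsilon^2=0$, the Frobenius with $\sigma(\varepsilon)=0$.

\begin{lem}\label{lem:tangent}
Let $\beta\colon B\to\ov k[\varepsilon]$ be a local map. Suppose that the display over $(O[\varepsilon],(\pi))$ attached to $\beta$ has a frame $\bX(0)$, lifting the given frame over $O$, in which the $\msf Z$-structure is the constant point $\msf z$. Then $\beta$ is constant.
\end{lem}
\begin{proof}
Write $\beta(z)=\ov\theta\varepsilon$. Any lift $\theta\in O^{r+1}$ of $\ov\theta$ defines a map of prisms $\mfr S\to O[\varepsilon]$ by $z\mapsto\theta\varepsilon$. It gives a frame $\bX(\Jac(\Phi)(0)\theta\varepsilon)$, in which the $\msf Z$-structure is the tangent vector $\ov\theta$ of $\msf Z_{\msf S}$. By Lemma \ref{lem:first}, $\Jac(\Phi)(0)\theta$ is divisible by $\pi$. By \eqref{eq:kernel}, we can choose $\theta$ so that it is zero. Then the two frames coincide, again by Lemma \ref{lem:first}. So $\ov\theta=0$.
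\end{proof}

\begin{lem}\label{lem:inj}
Let $d'\in O\llbracket s\rrbracket$ have constant term $-\pi$, where $d'=-\pi$ is allowed, and let $V=O\llbracket s\rrbracket/d'$. Let $\beta_1,\beta_2\colon B\to V$ be local maps with $\beta_1f=\beta_2f$. If they induce the same $\msf Z$-structure over $(O\llbracket s\rrbracket,(d'))$, then $\beta_1=\beta_2$.
\end{lem}
\begin{proof}
Suppose not, and let $m\geq1$ be maximal with $\beta_1\equiv\beta_2$ modulo $s^m$. Put
\[
    \mfr T=O\llbracket s\rrbracket\times_{O[s]/s^m}O\llbracket s\rrbracket=O\llbracket s\rrbracket[e]/(e^2-s^me),\qquad e=(0,s^m),\quad\sigma(e)=e^q.
\]
Then $\mfr T/d'=V\times_{V/s^m}V$, and $(\beta_1,\beta_2)$ makes $(\mfr T,(d'))$ a prism over $B$. The map $R\to\mfr T/d'$ factors through the diagonal, so the display over $\mfr T$ is pulled back from $O\llbracket s\rrbracket$. The ring $\mfr T/\pi$ is reduced, and the $\msf Z$-structure is the same on its two branches. So the $\msf Z$-structure is pulled back as well. Now reduce modulo $s$, so that $\mfr T/s=O[\varepsilon]$. We obtain a map $B\to\ov k[\varepsilon]$ that is nonconstant by the choice of $m$, and whose display and $\msf Z$-structure are constant. This contradicts Lemma \ref{lem:tangent}.
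\end{proof}

\subsection{Identification of the local ring}

\begin{prop}\label{prop:localring}
The completed local ring $D$ of $\cl Y$ at the point corresponding to $\msf z$ is isomorphic to $B$ over $R$. If a boundary divisor $\Delta'$ of $\msf Z$ has the monomial equation $z^n$ in $B'$, then $\delta_{\Delta'}(\beta)=v(\beta(z^n))$ for every point $\beta$ of $B$.
\end{prop}
\begin{proof}
Proposition \ref{prop:crystal} gives a map $S\to B$, as $B$ is normal. The formula for $\delta_{\Delta'}$ follows by extending $\beta$ to $B_\infty$. It shows that the ideal $J$ defining $\cl Y$ has the same valuations on $B$ as a monomial. So $JB$ is generated by that monomial, and we get a map $\Spec B\to\cl Y$. By Proposition \ref{prop:sp}, it induces a local map $D\to B$.

This map is finite. Otherwise there is a prime $\mfr p\supset\mfr m_DB$ with $\dim B/\mfr p=1$. Normalizing $B/\mfr p$ gives a nonconstant map $\beta_1\colon B\to\ov k\llbracket s\rrbracket$ such that $\beta_1f$ is constant. Its $\msf Z$-structure over $(O\llbracket s\rrbracket,(\pi))$ is a point $\zeta\in\msf F(\ov k\llbracket s\rrbracket)$. Choose a point $\beta$ of $B$ centered at $\mfr p$, so that $\ov k\llbracket s\rrbracket\subset\kappa$. Both $O\llbracket s\rrbracket$ and $W(O_{C^\flat})$ map to $W(\kappa)$ as prisms over $B$. So the image of $\zeta$ in $\msf F(\kappa)$ is $\ov\zeta_\beta$. As $\mfr p\supset\mfr m_DB$, Proposition \ref{prop:sp} gives $\ov\zeta_\beta=\msf z$. Thus $\zeta$ is constant. This contradicts Lemma \ref{lem:inj}, applied with $\beta_2$ the constant map.

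By excellence, $D$ is a normal domain of dimension $r+1$. So $D\to B$ is injective, and it suffices to show that its degree is one. Suppose not, and choose a closed point of $\Spec D[1/\pi]$ over which the map is \'etale. Its fiber gives two different local maps $\beta_1,\beta_2$ from $B$ to the ring of integers of a finite extension of $\breve F$ that agree on $D$. They define the same point of $Y$. So their $\msf Z$-structures agree over $W(O_{C^\flat})$, and hence over $O\llbracket s\rrbracket$, because $\ov k\llbracket s\rrbracket\to O_{C^\flat}$ is injective. This contradicts Lemma \ref{lem:inj}.
\end{proof}

\begin{thm}\label{thm:main}For every versal pair, the model $\cl Y$ satisfies \textup{(1)} and \textup{(2)} of Theorem \ref{thm2:main}.
\end{thm}
\begin{proof}
By functoriality, Proposition \ref{prop:localring} describes all completed local rings at closed points. The rings given by \eqref{eq:shape} are regular. They are log smooth over $O$ because $d\log\wtd t$ is nonzero at the closed point. If $\msf L=1$, then all $m_i$ equal $1$.

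View a component $E$ of the special fiber as a valuation. By Proposition \ref{prop:localring}, exactly one boundary component $\Delta'$ of $\msf Z$ has $\delta_{\Delta'}(E)>0$, and it has the same multiplicity as $E$. Different branches through a closed point receive different labels $\Delta'$. So the crossings are strict, and we get a map from the cone complex of $\cl Y$ to that of $\msf Z$ that is an isomorphism on each cone.

By \cite[Chapter III, Theorem 4.1]{KKMS73}, there is $N_0$ such that the polyhedral complex of $\msf Z\to\bb A^1$ has a projective unimodular triangulation after scaling by $N_0$. Pull it back to $\cl Y$. The resulting log blowup of the log base change to $O[\pi^{1/N_0}]$ is log smooth, has free monoids, and has reduced special fiber. It is therefore strictly semistable.
\end{proof}

For $R=R_{\cl G,\mu}$, the completion of $\cl Y$ is a formal model of the inverse image of the tube by Theorem \ref{thm:Ito} (3). The stabilizer of $x$ in $G_b(F)$ acts on the versal pair by universality, so it acts on $\cl Y$.

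\section{Special affinoids and Shimura varieties}\label{sec:appl}

\subsection{Relation to special affinoids}

In this section, $K=\cl G(1)$, the element $b=\mu(-\pi)w$ has length zero, and $g_0=w$. Recall the following from \cite[Section 3]{Tak25}. Let $\lambda$ be the rational cocharacter with $\lambda-qw\sigma\lambda=\mu$, and let $e$ be its denominator, which is prime to $p$. Index the coordinates $u$ by roots $\alpha$, and put $r_\alpha=\langle\alpha,qw\sigma\lambda\rangle>0$. Then $\cl W(0)$ is the inverse image of $\{v(u_\alpha)\geq r_\alpha\}$, and
\[
    \msf W(0)=\{(h,u')\in\msf G\times\bb A^r\mid h^{-1}\sigma(h)=i(u')w\}.
\]

\begin{prop}\label{prop:W0}
Statement \textup{(3)} of Theorem \ref{thm2:main} holds.
\end{prop}
\begin{proof}
Define $\psi\colon\msf W(0)\times\bb G_m\to\msf Z_{\msf S}[1/t]$ by
\[
    t=\tau^e,\qquad u_\alpha=\tau^{er_\alpha}u'_\alpha,\qquad x=\tau^{e\lambda}h^{-1}.
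\]
As in \cite[Theorem 3.16]{Tak25}, we have $x\sigma(x)^{-1}=\mu(t)i(u)w$. The map $\psi$ is $\msf G(k)$-equivariant, so it is the base change of $\tau\mapsto\tau^e$. Its Galois group $\mu_e$ acts by $(h,\tau)\mapsto(h\zeta^{e\lambda},\zeta\tau)$. This action extends to $\msf W(0)\times\bb A^1$, and it is free there by the minimality of $e$.

In the chart $\msf m(1,i(u)w,t)$ of Construction \ref{const:X}, the map $\psi$ gives the point $(\tau^e,\tau^{e\lambda-e\mu})\cdot h^{-1}$ of $\wtd{\msf V}$. The first factor depends only on $\tau$, so it extends over $\tau=0$ by properness. By normality, we get a birational map
\[
    (\msf W(0)\times\bb A^1)/\mu_e\to\msf Z_2\times_{\msf G_\mu}\msf S,
\]
with $\msf Z_2$ as in the proof of Theorem \ref{thm:Z}. On $\tau=0$, its composite with the map to $\msf V$ is $h\mapsto(\lim_{\tau\to0}\tau^{e\lambda})h^{-1}$. This is quasi-finite by the proof of \cite[Theorem 4.19]{Tak25}. By Zariski's main theorem, the map is an open immersion. Its image is smooth with smooth boundary, so the resolution (L3) does not change it.

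Thus $U=\msf W(0)/\mu_e$ is open in the special fiber of $\msf Z_{\msf S}$, has multiplicity $e$, and lies in $\msf F$. Since $\msf W(0)\to\bb A^r$ is finite, a point $y$ satisfies $\ov\zeta_y\in U$ if and only if $v(u_\alpha^\flat)\geq r_\alpha$ for all $\alpha$. By Proposition \ref{prop:sp}, $U$ corresponds to an $r$-dimensional open subset of $\cl Y_x$ whose tube is $\cl W(0)$. By Proposition \ref{prop:localring}, the special fiber of $\cl Y$ has a single branch of multiplicity $e$ along this subset. So the subset is open in the special fiber.
\end{proof}

\subsection{Depth-zero integral models of Shimura varieties}

Let $F=\bb Q_p$. Let $\mathscr S$ be a smooth $O$-model of a Shimura variety at a neat level that is hyperspecial at $p$. Suppose that its $p$-adic completion carries a display that induces the canonical $\cl G(\bb Z_p)$-local system and is a universal deformation at every closed point.

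Under (SV5), this holds for integral canonical models of abelian type when $p>2$ \cite{IKY23}. It holds more generally for the integral canonical models of \cite{MY26}. These are formally \'etale over the stack of apertures, and apertures agree with displays over complete regular local rings \cite[Section 1.1]{Ito25a}.

\begin{prop}\label{prop:global}
At every depth-zero level, the Shimura variety has a regular log smooth model, projective over $\mathscr S$, that satisfies \textup{(1)} and \textup{(2)} of Theorem \ref{thm2:main}. The action of $\msf L(k)$ extends to it, and so do the prime-to-$p$ Hecke correspondences that respect the display.
\end{prop}
\begin{proof}
The affine open subsets of the completion of $\mathscr S$ are versal pairs. Choose a common $N$ in Proposition \ref{prop:ideal} for a finite affine cover. The integral closures of the ideals $J$ then glue. They contain a power of $p$, so they define an ideal on the normalization of $\mathscr S$ in the Shimura variety of level $K$. Take its normalized blowup and apply Theorem \ref{thm:main}. The last claim follows from functoriality.
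\end{proof}

\section{The log canonical model and wild components}\label{sec:wild}

\subsection{Comparison of differents}

The map $f\colon R\to B$ of Section \ref{ssec:lift} is not explicit. In this section, we show that it nevertheless has the same Jacobian as $\ov\Phi$. Lift $f$ to a ring map $\wtd f\colon O\llbracket u,t\rrbracket\to\mfr S$ that sends $t$ to $\wtd t$ and sends $u$ into the ideal $(z)$.

\begin{prop}\label{prop:different}
The cokernel of $\Jac(\ov\Phi)$ on $B'^{r+1}$ is a module over $B'/\ov t=B/\pi$. It is isomorphic to the cokernel of $\Jac(\wtd f)$ on $B^{r+1}$.
\end{prop}
\begin{proof}
For $\theta'\in\mfr S^{r+1}$, consider the ring map $\wtd f+\theta'\varepsilon\colon O\llbracket u,t\rrbracket\to\mfr S[\varepsilon]$. Together with the image of $t-\pi$, it makes $\mfr S[\varepsilon]$ a prism over $R$. By Lemma \ref{lem:first}, the display over this prism has frames $\bX(\Phi+\tau\varepsilon)$, where $\tau$ runs through a class $\mathrm{ks}(\theta')\in B^{r+1}$. The map $\mathrm{ks}$ is linear, since each of these prisms is a base change of the universal one over $\mfr S[M]$ with $M=\mfr S^{r+1}$. After setting $z=0$, the map $\wtd f+\theta'\varepsilon$ becomes a map of prisms. So $\mathrm{ks}$ is the identity modulo $\mfr m_B$, and it induces an automorphism of $B^{r+1}$.

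For $\theta\in\mfr S^{r+1}$, the ring map $z\mapsto z+\theta\varepsilon$ similarly makes $\mfr S[\varepsilon]$ a prism over $B$. As a prism over $R$, it corresponds to $\theta'=\Jac(\wtd f)\theta$. By Proposition \ref{prop:crystal}, it has a $\msf Z$-structure that lifts the tautological one. In a frame $\bX(\Phi+\tau\varepsilon)$, this $\msf Z$-structure is a vector $\eta\in B'^{r+1}$ with
\[
    \Jac(\ov\Phi)\eta=\tau\bmod\pi .
\]
Taking $\theta=0$ shows that $\ov t$ kills $\Cok\Jac(\ov\Phi)$. For general $\theta$, we see that $\mathrm{ks}\circ\Jac(\wtd f)$ takes values in
\[
    \Xi=\Ker\bigl(B^{r+1}\to\Cok\Jac(\ov\Phi)\bigr).
\]
The matrix $\Jac(\ov\Phi)$ is injective, since $\msf Z^\circ$ is \'etale over $\msf G_\mu$. So its cokernel has depth at least $r$, and $\Xi$ is free of rank $r+1$ over the regular ring $B$. It remains to show that $\mathrm{ks}\circ\Jac(\wtd f)\colon B^{r+1}\to\Xi$ is injective modulo $\mfr m_B=(z)$.

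Suppose that $\theta$ maps into $\mfr m_B\Xi$. Then there is a frame with $\tau=\sum_iz_i\tau_i$, where $\tau_i\equiv\Jac(\ov\Phi)\eta_i$ modulo $\pi$. By injectivity, the $\msf Z$-structure in this frame is $\eta=\sum_iz_i\eta_i$. After setting $z=0$, both the frame and the $\msf Z$-structure are constant. Lemma \ref{lem:tangent} gives $\theta\equiv0$ modulo $\mfr m_B$.
\end{proof}

\subsection{The log canonical model}

From now on, $K=\cl G(1)$. On models over a versal pair, we use differentials that are continuous on $R$. That is, we push out along the map from $\Omega_{R/O}$ to its completion. These sheaves are coherent and commute with completion at closed points. A log smooth model $\cl Y'$ over $O'$ then has an effective vertical Cartier divisor $K_{\cl Y'/R}$, defined by the determinant of the log differential of the map to $R\otimes O'$. Let $a_{\cl Y'}(y)$ be its valuation at $y$.

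For a boundary divisor $D$ of $\msf V$, we write $\delta_D$ for $\delta_{x^*D}$. If $D$ is irreducible, then $\delta_D(y)$ is the value of a simple root on $\lambda(y)$. Also $\delta_\Theta(y)=\langle2\rho,\lambda(y)\rangle$.

\begin{thm}\label{thm:lc}
For every versal pair, the following hold.
\begin{enumerate}
    \item We have $2a_{\cl Y}=(q-1)\delta_\Theta+r$, and $K_{\cl Y/R}$ is semiample. Let $\cl Y\to\cl Y^\lc$ be the associated contraction.
    \item Each $\delta_D$ is the valuation of a vertical $\bb Q$-Cartier divisor on $\cl Y^\lc$.
    \item Let $\cl Y^\lc_{O'}$ be the normalization of $\cl Y^\lc\otimes O'$. Every component of its special fiber appears in every log smooth model $\cl Y'$ over $O'$.
\end{enumerate}
\end{thm}
\begin{proof}
On $B$, the divisor $K_{\cl Y/R}$ has the equation $\det\Jac(\wtd f)\cdot z_0\cdots z_j/\wtd t$. On $B'$, the divisor $K_{\msf Z/\msf G_\mu}$ has the equation $\det\Jac(\ov\Phi)\cdot z_0\cdots z_j/\ov t$. The order of a determinant along $z_i=0$ is the length of the cokernel there. So the formula in (1) follows from Propositions \ref{prop:different} and \ref{prop:localring} and Theorem \ref{thm:Z} (3).

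Since $\Theta$ is ample, Proposition \ref{prop:ideal} gives positive integers $c,N$ and an ideal $J\subset S$ with
\[
    v(y(J))=N(c-a_{\cl Y}(y))\quad\text{for all }y .
\]
Hence $J\cl O_{\cl Y}=\pi^{Nc}\cl O(NK_{\cl Y/R})$. So $K_{\cl Y/R}$ is semiample, and $\cl Y^\lc$ is the normalized blowup of $J$.

For (2), take $n$ such that $n\Theta\pm D$ are globally generated. Proposition \ref{prop:ideal} gives ideals $J_\pm$ with valuations $N'(c'-n\delta_\Theta\mp\delta_D)$. The normalized blowup of $J_+J_-$ is again $\cl Y^\lc$. So both ideals are invertible on $\cl Y^\lc$, and (2) follows.

For (3), we identify components of special fibers with their valuations. Let $\cl Y_1$ and $\cl Y_2$ be log smooth models over $O'$, and let $E$ be a component of $\cl Y_1$. The spectrum of the local ring of $E$ maps to $\cl Y_2$, and log forms pull back along this map. So
\begin{equation}\label{eq:discrepancy}
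    a_{\cl Y_1}(E)\geq a_{\cl Y_2}(E).
\end{equation}
The normalization $\cl Y_{O'}$ of $\cl Y\otimes O'$ is the log base change of $\cl Y$. So it is log smooth and has the same function $a_{\cl Y}$. Put $I=\pi^{Nc}\cl O(NK_{\cl Y'/R})$. By \eqref{eq:discrepancy} for the components of $\cl Y'$ and by normality, $J\cl O_{\cl Y'}=\mfr bI$ for an ideal $\mfr b\subset\cl O_{\cl Y'}$.

Let $E$ be a component of $\cl Y^\lc_{O'}$. It is also a component of $\cl Y_{O'}$, so \eqref{eq:discrepancy} shows that $\mfr b$ has valuation zero at $E$. Thus $J$ is invertible at the center $\xi$ of $E$ on $\cl Y'$, and the birational map $\cl Y'\dashrightarrow\cl Y^\lc_{O'}$ is defined at $\xi$. The local ring $\cl O_{\cl Y',\xi}$ then both dominates and is dominated by the valuation ring of $E$. So the two rings are equal.
\end{proof}

\subsection{A wild component}

In this section, $\cl G=\Res_{O_{F_2}/O_F}\GL_3$. So $\msf G=\GL_3\times\GL_3$, and $\sigma(g_1,g_2)=(g_2^{(q)},g_1^{(q)})$, where $g^{(q)}$ is the entrywise $q$-th power. In both factors, take $\mu(t)=\operatorname{diag}(t^{-1},1,1)$, and let $w$ be the permutation matrix with
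\[
    (\mu(t)w)^{-1}=\Pi=\begin{pmatrix}0&1&0\\0&0&1\\t&0&0\end{pmatrix}.
\]
Then $b=\mu(-\pi)w$ has length zero. Let $R=R_{\cl G,\mu}$ with $g_0=w$, which corresponds to $x=[1]$.

\begin{thm}\label{thm:wild}
Every log smooth model over $O'$ has a component whose multiplicity $m$ satisfies $q\mid m[F':\breve F]$. In particular, if there is a semistable model over $O'$, then $q$ divides $[F':\breve F]$.
\end{thm}
\begin{proof}
\emph{Step 1: an inequality.} A point $y$ gives matrices $g_1,g_2\in\GL_3(C^\flat)$ with
\[
    g_2^{(q)}=A_1^{-1}g_1,\qquad g_1^{(q)}=A_2^{-1}g_2,
\]
where $A_i^{-1}$ has elementary divisors $(t,1,1)$ and $v(t)=1$. Let $\lambda_1\geq\lambda_2\geq\lambda_3$ and $\nu_1\geq\nu_2\geq\nu_3$ be the valuations of the elementary divisors of $g_1$ and $g_2$. Taking determinants gives $\sum\lambda_i=\sum\nu_i=\frac1{q-1}$. So the $\lambda_i$ and $\nu_i$ are rational affine combinations of the $\delta_D$.

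Multiplying one row of a matrix by $t$ does not decrease these valuations. It also leaves the other two rows unchanged, and the elementary divisors of those two rows interlace those of both matrices. Hence
\[
    q\nu_1\geq\lambda_1\geq q\nu_2\geq\lambda_2\geq q\nu_3\geq\lambda_3,\qquad
    q\lambda_1\geq\nu_1\geq q\lambda_2\geq\nu_2\geq q\lambda_3\geq\nu_3 .
\]
Therefore each bracket in
\[
    \Psi=(q\lambda_2-\nu_2)+(\nu_2-q\lambda_3)+(\lambda_1-q\nu_2)+(\lambda_2-q\nu_3)
\]
is nonnegative. Solving the four equations, we find that $\Psi=0$ if and only if
\begin{equation}\label{eq:vertex}
    \lambda=(q^2\gamma,\gamma,\gamma),\qquad
    \nu=\Bigl(\frac{1+\gamma}q,\ q\gamma,\ \frac\gamma q\Bigr),\qquad
    \gamma=\frac1{(q-1)(q^2+2)} .
\end{equation}

\emph{Step 2: equality is attained.} Take $t=\pi^\flat$ with compatible rational powers. Put $s=q\gamma-\gamma/q=\frac{q+1}{q(q^2+2)}$, so that $0<s<1/q$. With $E_{ij}$ the matrix units, let
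\[
    \Pi'=(1+t^{1-s}E_{32})\,\Pi\,(1-t^sE_{31})=\begin{pmatrix}0&1&0\\-t^s&0&1\\0&0&t^{1-s}\end{pmatrix}.
\]
Let $D_1=\operatorname{diag}(t^\gamma,t^\gamma,t^{q^2\gamma})$ and $D_2=\operatorname{diag}(t^{\gamma/q},t^{q\gamma},t^{(1+\gamma)/q})$. Using $(q^4+q^2-2)\gamma=q+1$, we get
\[
    D_2^{-q}\Pi D_1=\begin{pmatrix}0&1&0\\0&0&1\\1&0&0\end{pmatrix},\qquad
    D_1^{-q}\Pi'D_2=\begin{pmatrix}0&1&0\\-1&0&t^{1/q-s}\\0&0&1\end{pmatrix}.
\]
Both matrices lie in $\GL_3(O_{C^\flat})$. By Lang's theorem, they equal $h_2^{(q)}h_1^{-1}$ and $h_1^{(q)}h_2^{-1}$ for some $h_1,h_2\in\GL_3(O_{C^\flat})$. Then $g_i=D_ih_i$ solves the equations of Step 1 for $A=(\Pi^{-1},\Pi'^{-1})$, and it has the invariants \eqref{eq:vertex}.

The point $(A,t)\in\msf G_\mu(O_{C^\flat})$ specializes to the image of the origin of $\msf S$. By Lemma \ref{lem:slice}, it is $\sigma$-conjugate under $\msf G(O_{C^\flat})$ to a point $(u^\flat,t)$ of $\msf S$ with $v(u^\flat)>0$. Setting $u=(u^\flat)^\sharp$ and applying Lemma \ref{lem:tilt} gives a point $y$ of $S$ with $\Psi(y)=0$.

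\emph{Step 3: conclusion.} By Theorem \ref{thm:lc} (2), $\Psi$ is the valuation of an effective vertical $\bb Q$-Cartier divisor on $\cl Y^\lc_{O'}$. By Step 2, its support is not the whole special fiber. So some component $E$ has $\Psi(E)=0$. By \eqref{eq:vertex}, we have $\nu_1-\nu_3=1/q$ at $E$.

The function $\nu_1-\nu_3$ is a sum of two of the $\delta_D$. By Proposition \ref{prop:localring}, it is the valuation of a Cartier divisor on $\cl Y$. So $1/q$ lies in the value group of $E$. By Theorem \ref{thm:lc} (3), $E$ is a component of the given log smooth model. If its multiplicity there is $m$, then its value group is $\frac1{m[F':\breve F]}\bb Z$. The theorem follows.
\end{proof}

\end{document}
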